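\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sp}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}

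\begin{document}

\title[Homeomorphisms of the plane in positive characteristic]{Homeomorphisms of the projective plane and of the formal plane in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bijective endomorphisms of the projective plane over an algebraically closed field of positive characteristic. The answer gives a presentation, by an amalgamated product, of the automorphism group of the perfection of the plane and, over an uncountable field, of the group of all Zariski homeomorphisms. The formal plane behaves in the opposite way. We show that Kedlaya's theorem on automorphisms of perfect power series has no analogue in two variables: ordinary automorphisms, partial Frobenius maps and shears do not generate a dense subgroup. Both results rely on a tree of purely inseparable subfields.
\end{abstract}

\maketitle

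Fix an algebraically closed field $k$ of characteristic $p>0$, and endow $\PP^2(k)$ with the Zariski topology. Our aim is to describe the homeomorphisms of this space by generators and relations, beginning with those given by morphisms, and to compare the answer with what happens in the formal neighborhood of a point.

In characteristic zero, a bijective endomorphism of $\PP^2$ is linear by Zariski's Main Theorem. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} proved much more: every Zariski homeomorphism of $\PP^2$ is then a linear map composed with a field automorphism. In characteristic $p$, a bijective endomorphism of the line is still linear up to a power of Frobenius. This fails for the plane. If $q$ is a power of $p$ and $g$ is a binary form of degree $q$, the endomorphism
$$(x:y:z)\mapsto (x^q:y^q:z^q+g(x,y))$$
is bijective. We call these well-known maps \emph{triangular}. They include the Frobenius map $\Fr:(x:y:z)\mapsto(x^p:y^p:z^p)$.

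Over uncountable fields, Castle and O'Gorman \cite{CO} recently proved that a homeomorphism of $\PP^2$ is a field automorphism followed by a universal homeomorphism. The remaining problem is thus to find all bijective endomorphisms, and as far as we know it was open. The closest earlier results concern morphisms of degree $p$. These are quotients by foliations, as developed by Rudakov and Shafarevich \cite{RS} and Ekedahl \cite{Ek}. Ganong \cite{Ga} classified those from the affine plane to itself, and Hara and Sawada \cite{HS} studied the globally $F$-regular quotients of $\PP^2$. In section \ref{sect-proj} we solve the problem in every degree.

\begin{thmx}\label{thmA}
Every bijective endomorphism of $\PP^2$ over $k$ is a composite of linear automorphisms and triangular endomorphisms.
\end{thmx}

A bijective endomorphism factors into steps of degree $p$, through surfaces which are in general singular. The main point of the proof is that the foliation defining each step has a complete rational leaf avoiding all singularities. It has therefore positive degree, and this forces the intermediate surfaces to be the cones $\PP(1,1,p^n)$.

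To describe the relations, let $J$ be the group of permutations of $\PP^2(k)$ of the form
$$(x:y:z)\mapsto (ax+by:cx+dy:z+g(x,y)^{1/q}),\qquad ad-bc\neq 0,$$
with $q$ and $g$ as above. Then $B=J\cap\PGL_3(k)$ is the stabilizer of $(0:0:1)$ in $\PGL_3(k)$. Let $G$ be the group generated by $\PGL_3(k)$ and $J$. The next statement is a projective counterpart of the theorem of Jung \cite{Ju} and van der Kulk \cite{vdK}. Its second part uses \cite{CO}.

\begin{thmx}\label{thmB}
The group $G$ is the amalgamated product $\PGL_3(k)*_BJ$. Moreover:
\begin{enumerate}
\item[(i)] The group of $k$-automorphisms of the perfection of $\PP^2$ is $G\rtimes\langle\Fr\rangle$.
\item[(ii)] If $k$ is uncountable, the group of Zariski homeomorphisms of $\PP^2(k)$ is $G\rtimes\Aut(k)$.
\end{enumerate}
\end{thmx}

The local version of the problem goes back to Kedlaya \cite{Ke}. Answering a question of Weinstein, he proved that the continuous automorphisms of the ring of perfect power series in one variable are generated by Frobenius and the ordinary automorphisms. He also brought up the classification in two variables, that is, for the $(x,y)$-adic completion $S$ of $k[x^{1/p^\infty},y^{1/p^\infty}]$. He lists three kinds of automorphisms of $S$:
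\begin{itemize}
\item the \emph{ordinary} ones, induced by the $k$-automorphisms of $k[[x,y]]$;
\item the \emph{partial Frobenius maps} $(x,y)\mapsto(x^{p^m},y^{p^n})$, with $m,n\in\Z$;
\item the \emph{shears} $(x,y)\mapsto(x,y+g(x))$, where $g$ is a perfect power series without constant term.
\end{itemize}
Let us call \emph{tame} the elements of the group they generate. In view of Theorem \ref{thmA}, one may expect every continuous automorphism to be tame, or at least a limit of tame ones. This is false, already for the germs of the elements of $J$ at $(0:0:1)$.

\begin{thmx}\label{thmC}
Let $f\in k[x^{1/p^\infty},y^{1/p^\infty}]$ be homogeneous of degree one, and consider the automorphism of $S$ given by
$$\phi_f:(x,y)\mapsto\Big(\frac{x}{1+f},\frac{y}{1+f}\Big).$$
If $f$ is not a linear form, then no tame automorphism agrees with $\phi_f$ on $x$ and $y$ modulo terms of degree $>4$.
\end{thmx}

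Adding these maps to the list does not help, nor does adding finitely many others of the same nature. Say that an automorphism of $S$ is \emph{bounded} if the exponents occurring in it and in its inverse have bounded denominators.

\begin{thmx}\label{thmD}
Let $\Gamma$ be the group generated by the tame automorphisms, all the $\phi_f$, and an arbitrary finite set of bounded automorphisms. Then some bounded automorphism of $S$ is not a limit of elements of $\Gamma$.
\end{thmx}

The common tool is a tree, built in section \ref{sect-tree} on the pattern of the tree of $\mathrm{SL}_2$ \cite{Se}, whose vertices are subfields of a perfect field. Its geodesics are the power towers of Grabowski \cite{Gr}. This tree is very sensitive to small perturbations, so in section \ref{sect-red} we map it to a second tree which is not. The comparison of exponents used there is close to the one in \cite{Ke}. Theorems \ref{thmC} and \ref{thmD} are proved in section \ref{sect-wild}. They rule out the expected classification of the automorphisms of $S$ but do not supply another one. We make no claim in dimension three or more.

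\vskip 5mm

Throughout, varieties are irreducible and defined over $k$, and the letters $q$ and $Q$ denote powers of $p$. Automorphisms of $S$ are continuous and $k$-linear.

\section{Purely inseparable extensions and the tree of models}\label{sect-tree}

We first recall the dictionary between bijective morphisms, subfields and foliations. We then arrange these subfields in a tree.

\vskip 3mm

{\bf Notation and terminology.}
For a domain $A$ of characteristic $p$, we write $A^q$ for its subring of $q$-th powers and $A^{\perf}=\bigcup_qA^{1/q}$ for its perfection. The smooth locus of a variety $X$ is $X_{\reg}$. The cone $\PP(1,1,q)$ is $\Proj k[x,y,w]$, where $x,y,w$ have degrees $1,1,q$. It is normal, and it is singular at $(0:0:1)$ when $q>1$.

\subsection{Reminder on bijective morphisms and foliations}\label{sect-rem}

Let $\pi:X\to Y$ be a bijective morphism between normal projective varieties. It is finite, hence a homeomorphism, and hence radicial (see for instance the last section of \cite{BFMQ}). Thus $k(X)$ is purely inseparable over $k(Y)$, and $\SO_Y=\SO_X\cap k(Y)$ by normality. In particular $Y$ is determined by $X$ and the subfield $k(Y)$. For an intermediate field $E$, the morphism $\pi$ factors through the normalization of $Y$ in $E$.

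Assume $X$ is a surface and $k(X)$ is purely inseparable of degree $p$ over $E$. The $E$-derivations of $k(X)$ form a line over $k(X)$, stable under $p$-th powers, and $E$ is the kernel of each nonzero one. This line defines a saturated subsheaf $\F_E$ of the tangent sheaf of $X_{\reg}$. It is invertible, and it is a subbundle outside a finite set \cite{RS,Ek}.

\subsection{The tree of models}

Let $K$ be a field of characteristic $p$ with $[K:K^p]=p^2$.

\begin{defn}
\begin{enumerate}
\item A \emph{model} of $K$ is a field $E$ such that $K^Q\subset E\subset K^{1/Q}$ for some $Q$.
\item A \emph{chain} is a sequence of models $E_0\supset\dots\supset E_n$ with $[E_i:E_{i+1}]=p$. It is \emph{reduced} if $E_{i+2}\neq E_i^p$ for all $i\leq n-2$.
\item The graph $\T(K)$ has for vertices the classes $[E]=\{E^{p^n}\mid n\in\Z\}$ of models. An edge joins $[E]$ and $[E']$ whenever $E'\subset E$ has degree $p$.
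\end{enumerate}
\end{defn}

Every model satisfies $[E:E^p]=p^2$, since this degree is invariant under finite extensions. If $E'\subset E$ has degree $p$, then so does $E^p\subset E'$. Hence every path in $\T(K)$ is represented by a chain, and the path has no backtracking exactly when the chain is reduced.

\begin{lem}\label{lem-chain}
A chain $E_0\supset\dots\supset E_n$ with $n\geq1$ is reduced if and only if $E_n\not\subset E_0^p$. In that case $E_1=E_nE_0^p$.
\end{lem}

\begin{proof}
If $E_{i+2}=E_i^p$ then $E_n\subset E_0^p$. Conversely, assume the chain is reduced. It is enough to prove $E_1=E_nE_0^p$, which is clear for $n=1$. For $n\geq 2$ we have $E_2=E_nE_1^p$ by induction, so $E_nE_0^p$ contains both $E_2$ and $E_0^p$. These are distinct subfields of index $p$ in $E_1$, so they generate $E_1$.
\end{proof}

\begin{prop}\label{prop-tree}
The graph $\T(K)$ is a tree.
\end{prop}

\begin{proof}
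Any two vertices have representatives $E'\subset E$. This extension is finite and purely inseparable, so it can be refined to a chain, and the graph is connected. A closed path of length $n\geq1$ without backtracking would give a reduced chain with $E_n=E_0^{p^m}$ and $m\geq1$, contradicting Lemma \ref{lem-chain}.
\end{proof}

\section{Homeomorphisms of the projective plane}\label{sect-proj}

In this section we prove Theorems \ref{thmA} and \ref{thmB}. We show that the foliations occurring in a bijective endomorphism are positive, and we list the positive foliations on cones.

\subsection{Positive foliations}

\begin{defn}
Let $X$ be a normal projective surface, with $k(X)$ purely inseparable of degree $p$ over $E$. We say that $E$ is \emph{positive} on $X$ if $\deg\nu^*\F_E>0$ for some morphism $\nu:\PP^1\to X_{\reg}$.
\end{defn}

The next proof uses the classical remark that the tangent sheaf of a leaf maps to the foliation.

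\begin{prop}\label{prop-pos}
Let $\pi:X\to\PP^2$ be a bijective morphism from a normal projective surface, such that $k(\PP^2)\not\subset k(X)^p$. Let $E$ be an intermediate field with $[k(X):E]=p$. Then $E$ is positive on $X$.
\end{prop}

\begin{proof}
The differential $d\pi$ is nonzero by hypothesis and it kills $\F=\F_E$, so its generic rank is one. Let $Z$ be the finite set of points where $X$ is singular or $\F$ is not a subbundle. Choose $P\notin Z$ at which $d\pi$ has rank one. Near $P$, the kernel of $d\pi$ at each point is the fiber of $\F$. Since $\pi(P)\notin\pi(Z)$, there is a line $\ell$ through $\pi(P)$ which misses $\pi(Z)$ and is not tangent to the image of $d\pi_P$.

Let $\nu:C\to X\setminus Z$ be the normalization of the irreducible curve $\pi^{-1}(\ell)$. The map $\pi\circ\nu:C\to\ell$ is purely inseparable, so $C\simeq\PP^1$. By the choice of $\ell$, its differential vanishes at the point over $P$. So it is not an isomorphism, and its differential vanishes identically.

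It follows that the composite $T_C\to\nu^*T_X\to\nu^*(T_X/\F)$ is zero near the point over $P$. It is zero everywhere because its target is locally free. Thus $d\nu$ maps $T_C$ to $\nu^*\F$. This map is nonzero as $\nu$ is birational onto its image, so $\deg\nu^*\F\geq\deg T_C=2$.
\end{proof}

\begin{prop}\label{prop-cone}
Let $E$ be positive on $X=\PP(1,1,q)=\Proj k[x,y,w]$. If $q>1$, then $E$ is the function field of one of the following surfaces:
\begin{enumerate}
\item $\Proj k[x,y,w^p]$;
\item $\Proj k[x^p,y^p,w+g(x,y)]$, for some form $g$ of degree $q$.
\end{enumerate}
If $q=1$, then (1) holds after a linear change of the coordinates $x,y,w$.
\end{prop}

\begin{proof}
If $q=1$ then $\F_E\simeq\SO(m)$ with $m>0$. By the Euler sequence, $m=1$ and $\F_E$ is given by a vector field with constant coefficients. We may take this field to be $\partial_w$, which gives (1).

Assume $q>1$, so that $p$ divides $q$. The surface $X_{\reg}$ maps to $\PP^1$ by $(x:y)$. It is covered by two affine planes, with coordinates
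$$(s,t)=(x/y,\,w/y^q)\qquad\text{and}\qquad(s',t')=(1/s,\,t/s^q).$$
The complement of the first one is the fiber $L=\{s'=0\}$. On the first plane, $\F_E$ is generated by a field $\delta=a\partial_s+b\partial_t$ with $a,b\in k[s,t]$ coprime. As $\partial_s(s^q)=0$, we have
$$\delta=-s'^2a\,\partial_{s'}+s'^qb\,\partial_{t'}.$$
Give $s,t$ the degrees $1,q$. Then $\F_E\simeq\SO(mL)$ with $m=\min(2-\deg a,\,q-\deg b)$. The fiber $L$ has nonnegative degree on complete curves, so $m>0$. Hence $a$ and $b$ lie in $k[s]$, with $\deg a\leq1$ and $\deg b\leq q-1$.

If $a=0$ then $E=k(s,t^p)$, which is (1). Otherwise, the map from $\F_E$ to the pull-back of $T_{\PP^1}$ has zero divisor $\{a=0\}+(2-\deg a-m)L$, which is at most one fiber. The statement is invariant under linear changes of $x,y$, so we may assume that this divisor is contained in $L$. Then $a$ is constant, and we take $\delta=\partial_s+b(s)\partial_t$.

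The derivation $\delta^p=b^{(p-1)}(s)\partial_t$ is a multiple of $\delta$, so $b^{(p-1)}=0$. This means that no exponent of $b$ is congruent to $-1$ modulo $p$. Therefore $b=-\gamma'$ for a polynomial $\gamma$ of degree at most $q$, and $E=\ker\delta=k(s^p,t+\gamma(s))$. This is (2) with $g=y^q\gamma(x/y)$.
\end{proof}

\subsection{Main results}

From now on in this section, $s=x/y$ and $t=z/y$ are affine coordinates on $\PP^2$. We put $K=k(s,t)$ and $K_n=k(s,t^{p^n})$. The latter is the function field of $\Proj k[x,y,z^{p^n}]\simeq\PP(1,1,p^n)$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\pi$ be a bijective endomorphism. We argue by induction on $[K:\pi^*K]$. If $\pi^*K=K$ then $\pi$ is a linear automorphism. If $\pi^*K\subset K^p$ then $\pi=\pi'\circ\Fr$, and the induction hypothesis applies to $\pi'$.

Otherwise, choose a chain $K=E_0\supset\dots\supset E_N=\pi^*K$. It is reduced by Lemma \ref{lem-chain}, and $E_N\not\subset E_i^p$ for all $i$. Let $X_i$ be the normalization of the target plane in $E_i$. By Proposition \ref{prop-pos}, the field $E_{i+1}$ is positive on $X_i$ for every $i<N$.

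By Proposition \ref{prop-cone}, we have $E_1=K_1$ after a linear change of coordinates on the source. Let $n\geq1$ be maximal such that $E_i=K_i$ for all $i\leq n$, and put $q=p^n$. We claim that for $0\leq j\leq n$ we have $N\geq n+j$ and
$$X_{n+j}=\Proj k[x^{p^j},\,y^{p^j},\,z^q+g_j(x,y)],$$
where the $g_j$ are forms of degree $q$ with $g_0=0$ and $g_{j}-g_{j-1}\in k[x^{p^{j-1}},y^{p^{j-1}}]$.

The claim holds for $j=0$. Assume it holds up to some $j<n$. Then $X_{n+j}\simeq\PP(1,1,p^{n-j})$ is singular, so $N>n+j$ and Proposition \ref{prop-cone} applies to $E_{n+j+1}$. In case (1) we would get
$$E_{n+j+1}=k\big(s^{p^j},\,(t^q+g_j(s,1))^p\big).$$
For $j=0$ this field is $K_{n+1}$, against the maximality of $n$. For $j\geq1$ it is $E_{n+j-1}^p$, and the chain would not be reduced. So case (2) holds, which is the claim for $j+1$.

For $j=n$, the claim says that $X_0\to X_{2n}$ is a triangular endomorphism. The induction hypothesis applies to $X_{2n}\to X_N$.
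\end{proof}

Let $H$ be the set of permutations of $\PP^2(k)$ of the form $\Fr^{-n}\circ\pi$, with $\pi$ a bijective endomorphism. It is a group. Indeed, conjugation by $\Fr$ only changes the coefficients of an endomorphism, and a power of $\Fr$ factors through $\pi$ by section \ref{sect-rem}. The perfection of $\PP^2$ is the inverse limit of $\PP^2$ along $\Fr$, and a morphism from this limit to $\PP^2$ factors through a finite stage. So $H$ is the group of $k$-automorphisms of the perfection. It acts on the tree $\T(K)$ by $h\cdot[E]=[(h^{-1})^*E]$. Put $o=[K]$ and $o_1=[K_1]$.

\begin{lem}\label{lem-action}
\begin{enumerate}
\item The group $\PGL_3(k)$ fixes $o$, and the stabilizer of $o_1$ in $\PGL_3(k)$ is $B$.
\item For $j\in J\setminus B$ we have $jo\neq o$. The geodesic from $o$ to $jo$ begins with the edge $\{o,o_1\}$ and ends with the edge $\{jo_1,jo\}$.
\end{enumerate}
\end{lem}

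\begin{proof}
A linear map fixes $o_1$ if and only if it preserves $\F_{K_1}$. This is the foliation by lines through $(0:0:1)$, whence (1).

For $j\in J\setminus B$ we have $j^*K=k(s,t+\gamma(s)^{1/q})$ with $q>1$. Taking $q=p^n$ minimal, we have $\gamma'\neq0$. The chain
$$K\supset K_1\supset\dots\supset K_n\supset k(s^p,t^q+\gamma)\supset\dots\supset k(s^q,t^q+\gamma)=(j^*K)^q$$
is reduced by Lemma \ref{lem-chain}, because $t^q+\gamma\notin K^p$. So the geodesic from $o$ to $j^{-1}o$ begins with $\{o,o_1\}$. Applying this to $j$ and to $j^{-1}$ gives (2).
\end{proof}

We need the following special case of the reconstruction theorem of Castle and O'Gorman. It is used only for part (ii) of Theorem \ref{thmB}.

\begin{thm}[\cite{CO}]\label{thm-CO}
Assume $k$ is uncountable. Every Zariski homeomorphism of $\PP^2(k)$ is the composite of the map induced by an automorphism of $k$ and of a universal homeomorphism over $k$, that is, of an element of $H$.
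\end{thm}

\begin{proof}[Proof of Theorem \ref{thmB}]
Consider a word $h=l_0j_1l_1\cdots j_rl_r$ with $r\geq1$, where $j_i\in J\setminus B$, $l_i\in\PGL_3(k)$, and $l_i\notin B$ for $0<i<r$. Put $h_0=1$ and $h_i=l_0j_1\cdots l_{i-1}j_i$, and join the successive vertices $h_io$ by geodesics. By Lemma \ref{lem-action}, for $0<i<r$ this path enters $h_io$ from $h_io_1$ and leaves it towards $h_il_io_1\neq h_io_1$. It has positive length and no backtracking, so $ho\neq o$ and $h\neq1$. This proves that $G=\PGL_3(k)*_BJ$.

A triangular endomorphism is an element of $J$ followed by a power of $\Fr$. By Theorem \ref{thmA}, $H$ is thus generated by $G$ and $\Fr$, and $\Fr$ normalizes $G$. If $\pi$ is given by forms of degree $d$ without common zero, send $\Fr^{-n}\circ\pi$ to $d/p^n$. This homomorphism is trivial on $G$ and injective on $\langle\Fr\rangle$, which proves (i).

The group $\Aut(k)$, acting on coordinates, normalizes $G$ and contains the permutation $\Fr$. By Theorem \ref{thm-CO} and (i), it only remains to see that $G\cap\Aut(k)$ is trivial. Suppose $\sigma\in\Aut(k)$ acts as $\Fr^{-n}\circ\pi$, with $\pi$ given by forms of degree $q=p^n$. Then $\pi$ restricts to a bijective endomorphism of degree $q$ of the line $z=0$, fixing $0,1,\infty$. This restriction is $s\mapsto s^q$, so $\sigma$ is the identity.
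\end{proof}

\section{Initial forms and reduction of the tree}\label{sect-red}

We turn to the formal plane. In this section and the next one, we put
$$R=k[[x,y]],\qquad K=\Frac R,\qquad \Lambda=R^{\perf}.$$
We have $[K:K^p]=p^2$, and we write $o=[K]\in\T(K)$. Let $v$ be the order of a series, so that $S$ is the completion of $\Lambda$ for $v$. An automorphism of $S$ is bounded exactly when it maps $\Lambda$ onto itself. Bounded automorphisms permute the models of $K$, so they act on $\T(K)$.

For a model $E$ with $K^Q\subset E\subset K^{1/Q}$, put $R_E=E\cap\Lambda$. This is the integral closure of $R^Q$ in $E$, and it is contained in $R^{1/Q}$. Hence $R_E$ is a normal complete Noetherian local domain of dimension two, with fraction field $E$ and perfection $\Lambda$.

\subsection{Two reductions of a model}

Fix an integer $\rho\geq2$. In the ring $\Lambda'=k[[x,y,\xi,\eta]]^{\perf}$, give weight $1$ to $x,y$ and weight $\rho$ to $\xi,\eta$. The initial form $\ini(g)$ of a nonzero element is its part of lowest weight, and $\ini$ extends multiplicatively to fractions. A substitution which changes each variable only by terms of higher weight preserves initial forms.

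For a subfield $L$ of $\Frac\Lambda'$, let $\ini(L)$ be the subfield of $k(x,y,\xi,\eta)^{\perf}$ generated by the initial forms of its nonzero elements. Let $\tau:\Lambda\to\Lambda'$ be the Taylor map $g\mapsto g(x+\xi,y+\eta)$, extended to fractions, and put $\kappa=k(x,y)^{\perf}$.

\begin{defn}
The \emph{initial field} of a model $E$ is $\ini(E)$. Its \emph{Taylor field} is
$$\overline E=\ini\big(K^{\perf}\cdot\tau(E)\big).$$
\end{defn}

Clearly $\ini(K)=k(x,y)$. The field $K^{\perf}\cdot\tau(K)$ contains $\xi$ and $\eta$, and involves only integral powers of them, so $\overline K=\kappa(\xi,\eta)$. Both constructions preserve inclusions and commute with $E\mapsto E^p$. Hence $\ini(E)$ is a model of $k(x,y)$ and $\overline E$ is a model of $\overline K$.

\begin{lem}\label{lem-deg}
For models $E'\subset E$, we have
$$[\ini(E):\ini(E')]=[E:E']=[\overline E:\overline{E'}].$$
In particular $E\mapsto\overline E$ induces a map $\T(K)\to\T(\overline K)$ sending edges to edges.
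\end{lem}

\begin{proof}
Let $L'\subset L$ be a finite extension inside $\Frac\Lambda'$. Elements of $L$ whose initial forms are linearly independent over $\ini(L')$ are linearly independent over $L'$. So the $\ini(L')$-span of the initial forms of $L$ has dimension at most $[L:L']$. This span is a domain, hence a field, and it equals $\ini(L)$.

Thus neither construction increases degrees. Apply this to the three steps of $K^Q\subset E'\subset E\subset K^{1/Q}$. The total degree is $Q^4$ both before and after reduction, so each of the three degrees is preserved.
\end{proof}

Taylor fields do not see small perturbations.

\begin{lem}\label{lem-stable}
Let $\epsilon$ be a bounded automorphism with $v(\epsilon(x)-x)>\rho$ and $v(\epsilon(y)-y)>\rho$. Then $\overline{\epsilon(E)}=\overline E$ for every model $E$.
\end{lem}

\begin{proof}
Extend $\epsilon|_\Lambda$ to a substitution $\epsilon'$ of $\Lambda'$ by
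$$\xi\mapsto\tau(\epsilon(x))-\epsilon(x),\qquad\eta\mapsto\tau(\epsilon(y))-\epsilon(y).$$
Since $\tau$ does not lower weights, $\epsilon'$ changes each of the four variables by terms of weight $>\rho$. So it preserves initial forms, and extends to fractions. We have $\epsilon'\circ\tau=\tau\circ\epsilon$, as these substitutions agree on $x$ and $y$. Therefore $\epsilon'$ maps $K^{\perf}\cdot\tau(E)$ onto $K^{\perf}\cdot\tau(\epsilon(E))$.
\end{proof}

\subsection{Comparison between the two reductions}

Let $a,b\in k[x,y]$, not both zero. We associate to them
$$\delta=a\partial_x+b\partial_y\qquad\text{and}\qquad\omega=b\xi-a\eta.$$
We write $\ker\delta$ for the kernel of $\delta$ in $k(x,y)$. The field $\overline K^p(\omega)$ has index $p$ in $\overline K$, and it is killed by $a\partial_\xi+b\partial_\eta$.

\begin{lem}\label{lem-compare}
If $\overline E=\overline K^p(\omega)$, then $\ini(E)=\ker\delta$.
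\end{lem}

\begin{proof}
Let $g\in R_E$ be nonzero and without constant term. Sort its monomials according to the $p$-adic valuation of their pair of exponents:
$$g=\sum_{n\geq n_0}g_n^{p^n},$$
where $n_0\in\Z$, and $g_n\in R$ has no monomial in $k[x^p,y^p]$. For $g_n\neq0$, put $G_n=\ini(g_n)$ and $d_n=\deg G_n$. The form $dG_n=\xi\,\partial_xG_n+\eta\,\partial_yG_n$ is nonzero. It is therefore the initial form of $\tau(g_n)-g_n$, of weight $d_n+\rho-1$. Let $I$ be the set of indices minimizing $p^n(d_n+\rho-1)$. Then
$$\ini(\tau(g)-g)=\sum_{n\in I}(dG_n)^{p^n},$$
since these terms have different degrees in $\xi,\eta$ and cannot cancel.

This element belongs to $\overline E\subset\kappa(\xi,\eta)$, so $I$ contains no negative integer. If $0\in I$, then applying $a\partial_\xi+b\partial_\eta$ gives $\delta(G_0)=0$.

Let $m$ be the least index with $p^md_m=v(g)$. For $n>m$ we have $p^nd_n\geq p^md_m$ and $p^n(\rho-1)>p^m(\rho-1)$, so $n\notin I$. Hence $m\geq0$, and $I=\{0\}$ if $m=0$. Now $\ini(g)$ is a sum of some $G_n^{p^n}$ with $n\geq m$. It is therefore a polynomial killed by $\delta$.

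We have shown that $\ini(E)\subset\ker\delta\subsetneq k(x,y)$. For large $Q$, Lemma \ref{lem-deg} gives
$$[\ini(E):k(x^Q,y^Q)]=[\overline E:\overline K^Q]=Q^2/p.$$
So $\ini(E)$ has index $p$ in $k(x,y)$, and it equals $\ker\delta$.
\end{proof}

The next result is the obstruction to approximation that we use.

\begin{prop}\label{prop-key}
Let $\phi$ be a bounded automorphism preserving $v$. Assume that, for some $q$, the field $M=\phi(K)^q$ is a proper subfield of $K$ and $\omega\in\overline M$. Let $\psi$ be a bounded automorphism such that
$$v\big(\psi^{-1}(x)-\phi^{-1}(x)\big)>\rho\qquad\text{and}\qquad v\big(\psi^{-1}(y)-\phi^{-1}(y)\big)>\rho.$$
Then some vertex of the geodesic from $o$ to $\psi o$ has a representative $E$ with $\ini(E)=\ker\delta$.
\end{prop}

\begin{proof}
Lemma \ref{lem-stable} applies to $\epsilon=\phi\circ\psi^{-1}$, so $[\overline{\psi(K)}]=[\overline{\phi(K)}]=[\overline M]$. The field $\overline M$ is a proper subfield of $\overline K$ by Lemma \ref{lem-deg}, and it contains $\omega\notin\overline K^p$. By Lemma \ref{lem-chain}, the geodesic from $[\overline K]$ to $[\overline M]$ passes through $[\overline K^p(\omega)]$.

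The geodesic from $o$ to $\psi o$ maps to a path from $[\overline K]$ to $[\overline M]$. As $\T(\overline K)$ is a tree, this path also passes through $[\overline K^p(\omega)]$. So one of the vertices has a representative $E$ with $\overline E=\overline K^p(\omega)$, and we conclude by Lemma \ref{lem-compare}.
\end{proof}

\section{Tame versus wild automorphisms of the formal plane}\label{sect-wild}

We now show that the initial field of $E$ detects the singularity of $R_E$. Convergence of automorphisms means convergence of the images of $x$ and $y$.

Let $T_0$ be the group generated by the ordinary automorphisms and by $(x,y)\mapsto(x^p,y)$. It contains the partial Frobenius maps. It also contains the bounded shears, since these are conjugate to ordinary shears by partial Frobenius maps.

\begin{lem}\label{lem-approx}
Let $\Sigma$ be a set of bounded automorphisms. Every element of the group generated by $\Sigma$ and the tame automorphisms is a limit of elements of the group generated by $\Sigma$ and $T_0$.
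\end{lem}

\begin{proof}
A shear is the limit of its truncations. So it suffices to check that $\alpha_n\to\alpha$ and $\beta_n\to\beta$ imply $\alpha_n\beta_n\to\alpha\beta$. For large $n$, the orders of $\alpha_n(x)$ and $\alpha_n(y)$ are at least some fixed $c>0$, so $v(\alpha_n(g))\geq c\,v(g)$ for all $g\in S$. We have $\alpha_n(g)\to\alpha(g)$ for monomials, and hence for all $g$ by this estimate. The same estimate gives $\alpha_n(\beta_n(x)-\beta(x))\to0$, and likewise for $y$.
\end{proof}

\subsection{Regular models}

\begin{lem}\label{lem-tame}
If $\psi\in T_0$, then $R_E$ is regular for every vertex $[E]$ of the geodesic from $o$ to $\psi o$.
\end{lem}

\begin{proof}
Each generator of $T_0$ fixes $o$ or sends it to a neighbor. So $o$ and $\psi o$ are joined by a path inside the orbit $T_0o$, and this path contains the geodesic. For $[E]$ in this orbit, the ring $R_E$ is isomorphic to $R$.
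\end{proof}

\begin{lem}\label{lem-euler}
If $\ini(E)=\ker(x\partial_x+y\partial_y)$, then $R_E$ is not factorial.
\end{lem}

\begin{proof}
By Euler's identity, $v(E^*)\subset p\Z$. Let $g$ be a prime element of $R_E$, and choose $Q$ with $g^Q\in R$. The spectra of $R_E$, $\Lambda$ and $R$ are homeomorphic, so $g^Q$ is a unit times a power of an irreducible series of $R$. The initial form of an irreducible series is a power of a linear form. Hence $\ini(g)=\ell^{v(g)}$ for a linear form $\ell$, and $\ini(g)\in k[x^p,y^p]$.

Units have constant initial forms. If $R_E$ were factorial, we would thus get $\ini(E)\subset k(x^p,y^p)$, whereas $x/y\in\ini(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $f,f'$ are homogeneous of degree one, then $\phi_f(f')=f'/(1+f)$, so that $\phi_f\circ\phi_{f'}=\phi_{f+f'}$. Thus $\phi_f$ is a bounded automorphism with inverse $\phi_{-f}$, and it preserves $v$.

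Assume $f$ is not linear. Let $q\geq p$ be minimal such that $g=f^q$ is a polynomial. Then $\gamma(u)=g(u,1)$ has nonzero derivative. Put $\phi=\phi_{-f}$, $M=\phi(K)^q$ and $\rho=4$. The series
$$\phi(x)^q=\frac{x^q}{1-g}\qquad\text{and}\qquad\phi(y)^q=\frac{y^q}{1-g}$$
lie in $R$ and are killed by $x\partial_x+y\partial_y$, so $M$ is a proper subfield of $K$. It contains $e=\phi(y)^{-q}=y^{-q}-\gamma(u)$, where $u=x/y$.

The difference $\tau(y^{-q})-y^{-q}$ has weight $2q\geq4$. The difference $\gamma(\tau(u))-\gamma(u)$ has initial form $\gamma'(u)(y\xi-x\eta)/y^2$, of weight $3$. Taking the initial form of $\tau(e)-e$, we find $y\xi-x\eta\in\overline M$.

Suppose a tame automorphism agrees with $\phi_f=\phi^{-1}$ modulo terms of degree $>4$. By Lemma \ref{lem-approx} we may take it in $T_0$, and we call it $\psi^{-1}$. Proposition \ref{prop-key} gives a vertex $[E]$ between $o$ and $\psi o$ with $\ini(E)=\ker(x\partial_x+y\partial_y)$. The local ring $R_E$ is regular by Lemma \ref{lem-tame} and not factorial by Lemma \ref{lem-euler}, a contradiction.
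\end{proof}

\begin{rem}
Kedlaya works over any perfect ring. A nonzero one maps to an algebraically closed field, and such a map sends tame automorphisms to tame automorphisms. So the case $f=x^{1/p}y^{1-1/p}$ of Theorem \ref{thmC} holds over every nonzero perfect ring.
\end{rem}

\subsection{Singular models}

By Lipman's theorem \cite{Li}, $\Sp R_E$ has a resolution whose exceptional divisor has simple normal crossings. We call such a resolution good.

\begin{defn}
The \emph{valence} of a model $E$ is the least integer $N\geq2$ for which $\Sp R_E$ has a good resolution on which each exceptional curve meets the others in at most $N$ points. We let $G_N$ be the set of bounded automorphisms $\psi$ such that all vertices of the geodesic from $o$ to $\psi o$ have valence at most $N$.
\end{defn}

The valence depends only on the ring $R_E$ up to isomorphism. It is therefore a function on the vertices of $\T(K)$, invariant under bounded automorphisms. The set $G_N$ is a group, being the stabilizer of the connected component of $o$ in the subgraph of vertices of valence at most $N$. Every bounded automorphism lies in some $G_N$.

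\begin{ex}\label{ex-G2}
The group $G_2$ contains $T_0$ by Lemma \ref{lem-tame}. It also contains every $\phi_f$. Indeed, let $R_i\subset R$ be the ring of series whose terms all have degree divisible by $p^i$. The fields $\Frac R_i$ form a chain. Each $R_i$ is the completed cone over a rational normal curve, so it is normal and is resolved by a single exceptional curve. If $f^{p^n}$ is a polynomial then $\phi_f(R_n)=R_n$. Hence the rings
$$R_0,\dots,R_n=\phi_f(R_n),\dots,\phi_f(R_0)$$
give a path from $o$ to $\phi_fo$ through vertices of valence $2$.
\end{ex}

Let $h$ be a product of $d\geq3$ pairwise non-proportional linear forms, with $d$ prime to $p$. Its partial derivatives $h_x,h_y$ are nonzero. Put $\delta_h=h_y\partial_x-h_x\partial_y$, so that $\ker\delta_h=k(x^p,y^p,h)$.

\begin{lem}\label{lem-valence}
If $\ini(E)=\ker\delta_h$, then $E$ has valence at least $d$.
\end{lem}

\begin{proof}
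We have $\ker\delta_h=\bigoplus_{i=0}^{p-1}k(x^p,y^p)h^i$, and $x\partial_x+y\partial_y$ acts on these summands by the distinct scalars $id$. A homogeneous element of degree prime to $p$ thus lies in a single summand with $i\neq0$. Its order along each linear factor of $h$ is congruent to $i$ modulo $p$, so it is nonzero. Moreover $v(E^*)$ is a subgroup of $\Z$ not contained in $p\Z$, because $h\in\ini(E)$. We obtain:
\begin{equation}\label{eq-ord}
\ord_\ell\ini(t)\neq0\quad\text{if $v(t)$ generates $v(E^*)$ and $\ell$ is a linear factor of $h$.}
\end{equation}

Suppose the valence is less than $d$, and take a good resolution realizing it. The valuation $v|_E$ is centered at the maximal ideal of $R_E$, and its residue field is transcendental over $k$. By a theorem of Zariski and Abhyankar \cite{Ab}, blowing up its center finitely many times turns this center into an exceptional curve $D$. We stop as soon as this happens. Either $D$ was on the given resolution or it is the last curve created. In both cases it meets the other exceptional curves in fewer than $d$ points. Call the remaining points of $D$ free.

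Taking initial forms identifies $k(D)$ with a field between $k((x/y)^Q)$ and $k(x/y)$, where $Q$ is such that $R^Q\subset R_E$. So the points $P_\ell$ of $D$ are indexed by the linear forms $\ell$ up to scalars. For $g\in E$ with $v(g)=0$, the order of $g|_D$ at $P_\ell$ has the same sign as $\ord_\ell\ini(g)$. Choose a factor $\ell$ of $h$ with $P_\ell$ free.

For a linear form $\lambda$, let $C_\lambda$ be the strict transform of the irreducible curve $\{\lambda^Q=0\}$ of $\Sp R_E$. It is integral and finite over a complete local ring, so it has a single closed point. Choose $\lambda$ such that $P_\lambda$ is free, differs from $P_\ell$, and is not on $C_\ell$. The divisor of $(\lambda/\ell)^Q$ is supported on $C_\lambda$, $C_\ell$ and the exceptional curves other than $D$. The restriction of this function to $D$ vanishes at $P_\lambda$. Hence $P_\lambda\in C_\lambda$, and so $P_\ell\notin C_\lambda$.

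Let $t$ be a local equation of $D$ at $P_\ell$. Then $\lambda^Q=ut^m$, where $m>0$ and $u$ is a unit at $P_\ell$. Both $\ini(u)$ and $\lambda^Q$ have order zero along $\ell$, so $\ord_\ell\ini(t)=0$. This contradicts \eqref{eq-ord}.
\end{proof}

It remains to produce an automorphism attached to $\delta_h$. We move along the level curves of $h$ by an amount involving $h^{1/p}$.

\begin{lem}\label{lem-flow}
There is a bounded automorphism $\phi$, preserving $v$ and the ring $R[h^{1/p}]$, such that $\phi(x)=x+h_y^2h^{1/p}$.
\end{lem}

\begin{proof}
Let $\theta$ and $c$ be new variables. By Taylor's formula, there is a polynomial $r$ such that
$$h(x+h_y^2\theta,\;y+h_y\theta c)-h(x,y)=h_y^2\theta\,\big(h_x+c+\theta\,r(x,y,\theta,c)\big).$$
By the formal implicit function theorem, the last factor vanishes for some $c\in k[[x,y,\theta]]$. With this choice,
$$(x,y,\theta)\mapsto(x+h_y^2\theta,\;y+h_y\theta c,\;\theta)$$
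is an automorphism of $k[[x,y,\theta]]$ which fixes $\theta^p-h$. It induces an automorphism of $R[h^{1/p}]$, and hence of its perfection $\Lambda$. The latter changes $x$ and $y$ by terms of order $>1$. So it preserves $v$ and extends to an automorphism of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
By Example \ref{ex-G2}, some $G_N$ contains $T_0$, all the $\phi_f$ and the given finite set. By Lemma \ref{lem-approx}, a limit of elements of $\Gamma$ is a limit of elements of $G_N$. Choose $h$ as above with $d>N$, and let $\phi$ be given by Lemma \ref{lem-flow}. We show that $\phi^{-1}$ is not such a limit.

Put $M=\phi(K)^p$ and $\rho=5d$. The field $M$ is contained in $K^p(h)$, so it is a proper subfield of $K$. It contains $e=\phi(x)^p=x^p+h_y^{2p}h$. In $\tau(e)-e$, the first summand contributes $\xi^p$, of weight $p\rho$. The second one contributes a series with initial form $h_y^{2p}(h_x\xi+h_y\eta)$, of weight $(2p+1)(d-1)+\rho$. This is less than $p\rho$, because $2p+1\leq5(p-1)$. Hence $h_x\xi+h_y\eta\in\overline M$.

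If some $\psi^{-1}\in G_N$ agreed with $\phi^{-1}$ modulo terms of degree $>\rho$, Proposition \ref{prop-key} would give a vertex $[E]$ between $o$ and $\psi o$ with $\ini(E)=\ker\delta_h$. Its valence would be at least $d>N$ by Lemma \ref{lem-valence}, contradicting $\psi\in G_N$.
\end{proof}

\end{document}
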